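\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumerate}

\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Jcal}{\mathcal{J}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\wt}{\widetilde}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\DeclareMathOperator{\sing}{Sing}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{On homaloidal hypersurfaces of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the reduced homaloidal hypersurfaces in $\P^4$ of sufficiently large degree: they form three explicit families. In any dimension, we show that a homaloidal hypersurface of large degree in $\P^n$ has a singular locus of dimension at least $(n-1)/2$, and that those attaining this bound have an equation $\sum G_i(x)y_i+g(x)=0$, where $G$ is a Cremona transformation. Both results come from a structure theorem: the polar map of every homaloidal hypersurface in $\P^n$ has bounded degree along the fibres of a fibration of relative dimension at least $n/2$.
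\end{abstract}
\maketitle

\section{Introduction}

Let $D=Z(f)\subset\P^n$ be a reduced complex hypersurface of degree $k$. The partial derivatives of $f$ define the \emph{polar map} $\nabla f\colon\P^n\dashrightarrow\check\P^n$, whose topological degree $d_t(D)$ is the \emph{polar degree}. One says that $D$ is \emph{homaloidal} when $d_t(D)=1$. The central problem of the subject is to classify these hypersurfaces. We begin by recalling what is known about it.

In the plane there are only three of them, by a theorem of I.~Dolgachev \cite[Thm.~4]{Do}: a smooth conic, a triangle, and a conic with a tangent line. T.~Fassarella and N.~Medeiros \cite{FM} gave a short proof and went on to list the plane curves of polar degree two and three. For $n\geq3$, J.~Huh \cite{Hu2} proved the conjecture of A.~Dimca and S.~Papadima \cite{DP} that smooth quadrics are the only homaloidal hypersurfaces with isolated singularities; polar degree two is treated in \cite{SST}.

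With non-isolated singularities the degree is no longer bounded. This was discovered by C.~Ciliberto, F.~Russo and A.~Simis \cite[Thm.~3.13]{CRS}, who found irreducible examples of arbitrarily large degree for every $n\geq 3$ and pointed to them as an obstacle to a classification. Further examples appear in \cite{FM,Hu1,DS}, and the homaloidal cubic surfaces are listed in \cite{ST}.

Our aim is to show that large degree is in fact a strong restriction. We describe the paper section by section.

\medskip
In Section~2 we start from the description of the fibres of the polar map as zeros of logarithmic forms \cite{FP,FM}. Let $X\to\P^n$ be a log resolution of $D$, let $\Delta$ be the reduced preimage of $D$, and let $H$ be the pull-back of a hyperplane. The residue theorem gives Proposition~\ref{P:residue}: \emph{if $D$ is homaloidal, then}
\begin{equation}\label{eq:vanishing}
\mathrm H^0(X,\,2K_X+\Delta+nH)=0.
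\end{equation}
The idea of playing a Cayley--Bacharach relation against the positivity of an adjoint divisor is familiar from the study of measures of irrationality \cite{BDELU}.

\medskip
In Section~3 we combine \eqref{eq:vanishing} with the method of Angehrn and Siu and with the boundedness of Fano varieties. The outcome is Theorem~\ref{T:fibration}: \emph{for every homaloidal $D\subset\P^n$ there is a rational fibration of $\P^n$, with general fibre $F$ of dimension at least $n/2$, such that the graph of $\nabla f|_F$ has degree bounded in terms of $n$ alone.}

\medskip
Section~4 extends the theorem of Huh to non-isolated singularities in large degree, and determines the extremal case. By Theorem~\ref{T:extremal}, \emph{if $D\subset \P^n$ is homaloidal and $k$ is large with respect to $n$, then $\dim\sing(D)\geq(n-1)/2$; if equality holds, then $n=2r+1$ and, in suitable coordinates,}
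\begin{equation}\label{eq:cremona}
f=G_0(x)\,y_0+\dots+G_r(x)\,y_r+g(x),\qquad x=(x_0,\dots,x_r),
\end{equation}
\emph{where $(G_0:\dots:G_r)$ is a Cremona transformation of $\P^r$.} Every Cremona transformation occurs.

\medskip
Section~5 contains our main result, Theorem~\ref{T:main}: \emph{the homaloidal hypersurfaces of large degree in $\P^4$ form exactly three families.} In the first two, $f$ is the equation of a pair of crossing lines or of a parabola in the variables $x_2$ and $x_0x_3+x_1x_4$, with coefficients in $\C[x_0,x_1]$. The third is given in the chart $x_0=1$ by
\begin{equation}\label{eq:third}
f=a(u)\,(x_3+ux_4)+b_0(u)+b_1(u)\,x_1+b_2(u)\,x_1^2,\qquad u=x_2+x_1^2 .
\end{equation}
It is easy to check that these forms, and those in \eqref{eq:cremona}, are homaloidal, and the underlying construction, a family of cones with moving vertex, is already present in \cite{CRS}. The content of the theorems is that there are no others.

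So the homaloidal threefolds are now known apart from finitely many algebraic families. We do not list the remaining families, and we do not compute the degree from which the theorems apply.

\medskip
Section~6 gives some consequences for rationality and normality, and an exceptional homaloidal threefold of degree nine.

\section{From logarithmic forms to adjoint divisors}

Throughout, $f$ is a reduced form of degree $k\geq2$ on $V=\C^{n+1}$, with $n\geq2$, and we put $D=Z(f)$ and $U=\P^n\setminus D$. Unless we say otherwise, $D$ is homaloidal. Subvarieties are irreducible. A \emph{fibration} is a dominant rational map with irreducible general fibre, and its fibres are understood to be closed.

Choose a smooth projective variety $X$ and a birational morphism $X\to\P^n$, which is an isomorphism over $U$, such that the reduced preimage $\Delta$ of $D$ has simple normal crossings and the polar map lifts to a morphism $\Phi\colon X\to\check\P^n$. Let $H$ and $L$ be the pull-backs of the hyperplane classes of $\P^n$ and $\check\P^n$, and put
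\[
M=H+L .
\]
This divisor is base point free and embeds $U$. We identify a subvariety $Z\not\subset D$ with its strict transform in $X$, and define
\[
\delta(Z)=M^{\dim Z}\cdot Z .
\]
This is the degree of the graph of $\nabla f|_Z$ in the Segre embedding. Since $H$ and $L$ are nef, we have $\deg Z\leq\delta(Z)$, and $\delta$ does not increase when we pass to a general linear section. A curve $C$ disjoint from $\sing(D)$ has $\delta(C)=k\deg C$. In particular $\delta(\P^n)\geq k$.

A linear form $\ell\in V^*$ defines a hyperplane $H_\ell$ and a section
\[
s_\ell=\ell\,\frac{df}{f}-k\,d\ell=\ell\cdot d\log(f/\ell^k)
\]
of the vector bundle $E=\Omega^1_X(\log\Delta)\otimes\Ocal_X(H)$. Note that $\det E=K_X+\Delta+nH$.

\begin{proposition}\label{P:residue}
Let $D$ be homaloidal.
\begin{enumerate}[{\rm1.}]
\item For general $\ell$, the zero scheme of $s_\ell$ is one reduced point.
\item $\mathrm H^0(X,2K_X+\Delta+nH)=0$.
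\item The class $K_X+\Delta+(n+1)H-M$ is effective.
\end{enumerate}
\end{proposition}
\begin{proof}
For general $\ell$ the divisor $\Delta+H_\ell$ has simple normal crossings. At a point of $H_\ell$ we have $s_\ell=-k\,d\ell$, which is therefore nonzero in $E$. At a point of $\Delta\setminus H_\ell$ the section is nonzero because its residues are. On $U\setminus H_\ell$ its zero scheme is the fibre of the polar map over $[\ell]$. This proves the first assertion.

The residue theorem \cite{GH} says that, for any section $\sigma$ of $K_X+\det E$, the residues of $\sigma/s_\ell$ at the zeros of $s_\ell$ add up to zero. Hence $\sigma$ vanishes at the unique zero. This is a general point of $X$, so $\sigma=0$.

Finally, the map $V^*\otimes\Ocal_X\to E$ given by $\ell\mapsto s_\ell$ is surjective over $U$, with kernel spanned by $\nabla f$. It induces a generically bijective map $\Phi^*(T_{\check\P^n}(-1))\to E$. Taking determinants, we see that $\det E-L$ is effective.
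\end{proof}

We shall need two more elementary facts.

\begin{lemma}\label{L:lift}
Let $F\not\subset D$ be a subvariety of dimension $m\geq1$, and let $\nu\colon\wt F\to F$ be a resolution on which the reduced preimage $\Delta_F$ of $D$ has simple normal crossings. Then $K_{\wt F}+\Delta_F+mH$ is effective. So is $K_{\wt F}+\Delta_F+(m-1)H$, unless the general curve section of $\wt F$ is rational and meets $\Delta_F$ in a single point.
\end{lemma}
\begin{proof}
For small rational $\epsilon>0$ the coefficients of $\Delta_F-\epsilon\nu^*D$ lie in $(0,1)$, and
\[
\Delta_F+jH\sim_\Q(\Delta_F-\epsilon\nu^*D)+(j+\epsilon k)H .
\]
By Kawamata--Viehweg vanishing, $\mathrm H^1(K_{\wt F}+\Delta_F+jH)=0$ for $j\geq0$. The same holds on general linear sections. Hence, if $C$ is the general curve section, the restriction map
\[
\mathrm H^0(\wt F,K_{\wt F}+\Delta_F+(m-1+j)H)\longrightarrow \mathrm H^0(C,K_C+\Delta_F|_C+jH)
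\]
is surjective for $j\geq0$. Now apply Riemann--Roch on $C$.
\end{proof}

The second one is a variant of an identity of Gordan and Noether \cite{GN}.

\begin{lemma}\label{L:lines}
Suppose $k\geq n+2$. Let $v$ be a holomorphic vector field on an open subset of $V$ such that $f(x+tv(x))=f(x)$ for all $t\in\C$. Then $\nabla f(v(x))=0$.
\end{lemma}
\begin{proof}
Let $J$ be the Jacobian matrix of $v$. Differentiation in $x$ gives
\[
\nabla f(x+tv)\cdot(I+tJ)=\nabla f(x).
\]
By Cramer's rule, $\nabla f(x+tv)$ has degree at most $n$ in $t$. Its coefficient of $t^{k-1}$ is $\nabla f(v)$.
\end{proof}

\section{Subvarieties on which the polar map has low degree}

We first gather the subvarieties with small $\delta$ into a fibration. The argument is the one used by Nadel \cite{Na} for Fano manifolds; see also \cite{EKL,HK}.

\begin{proposition}\label{P:chains}
For every $c\geq1$ there are a fibration $\pi_c$ of $\P^n$ and a dense open set $U_0\subset U$ with the following properties.
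\begin{enumerate}[{\rm1.}]
\item Every subvariety $Z$ that meets $U_0$ and has $\delta(Z)\leq c$ lies in a fibre.
\item The general fibre $F$ has $\delta(F)\leq(nc)^n$.
\end{enumerate}
\end{proposition}
\begin{proof}
The irreducible curves $C\not\subset\Delta$ with $\delta(C)\leq c$ form finitely many flat families over irreducible bases. We keep only the families that cover $X$, and choose $U_0$ disjoint from the members of the others.

Let $W\subset X\times X$ be a subvariety containing the diagonal, and let $\Ccal$ be the total space of one of our families. Consider the triples $(x,y,C)$ with $(x,y)\in W$ and $x\in C$, and choose a component of this set that dominates both $W$ and $\Ccal$. The corresponding curves $C\times\{y\}$ sweep out a subvariety containing $W$. Starting from the diagonal and repeating this operation as long as some choice enlarges the variety, we obtain
\[
W_0\subsetneq W_1\subsetneq\dots\subsetneq W_j,\qquad j\leq n .
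\]

Put $W(x)=\{y\mid(x,y)\in W_j\}$. Since $W_j$ cannot be enlarged, $W(x)=W(x')$ for general points $x,x'$ on a general member of any of the families. Let $\pi_c$ be the fibration given by the Stein factorization of the rational map $x\mapsto W(x)$, and shrink $U_0$ so that $\pi_c$ is regular on it. It contracts the general member of each family, hence every member that meets $U_0$. The first property follows by cutting $Z$ down to curves with general members of $|M|$.

By construction $\pi_c(x)=\pi_c(y)$ for general $(x,y)\in W_j$. Conversely, if $x,y$ are general points of a general fibre $F$, then $y\in W(y)=W(x)$. Replace $F$ by a resolution and the $W_i$ by suitable components of their intersections with $F\times F$. We get a chain that goes from the diagonal to $W_j=F\times F$, in which $W_{i+1}$ is swept out by curves $C\times\{y\}$ that meet $W_i$ and have $\delta(C)\leq c$.

Suppose $\delta(F)>(nc)^{\dim F}$. For $a\gg0$, counting sections gives an affine open set $T\subset F$ and a nonzero section of $\mathrm{pr}_1^*(aM)$ on $F\times T$ with multiplicity greater than $anc$ along the diagonal. Let $\mu_i$ be its multiplicity along $W_i$. By \cite[Prop.~5.2.13]{La}, differentiation in the directions of $T$ produces a section of the same bundle that does not vanish on $W_{i+1}$ and has multiplicity at least $\mu_i-\mu_{i+1}$ along $W_i$. Restricting it to a general curve $C\times\{y\}$ gives $\mu_i-\mu_{i+1}\leq ac$. As $\mu_j=0$, we get $\mu_0\leq anc$, a contradiction.
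\end{proof}

To the general fibre $F$ of $\pi_c$, of dimension $m$, we attach the number
\[
t(F)=\begin{cases}
n-1 & \text{if $m=0$,}\\
n-m & \text{if $m>0$ and $F$ is a linear space,}\\
n-m+\frac12 & \text{if $F$ is not a linear space.}
\end{cases}
\]

The next lemma is where \eqref{eq:vanishing} is used. It relies on the theorem of Angehrn and Siu \cite{AS} in the form given in \cite[Thm.~6.4]{Ko}. Let $A$ be an ample $\Q$-divisor on a smooth projective variety $Y$, let $y\in Y$, and let $\gamma_i$ be positive numbers with $\sum_{i=1}^{\dim Y}i/\gamma_i\leq1$. If $A^i\cdot Z>\gamma_i^{\,i}$ for every subvariety $Z\ni y$ of dimension $i>0$, then there is an effective $\Q$-divisor $\Theta\equiv A$ such that $y$ is an isolated zero of the multiplier ideal $\Jcal(\Theta)$.

\begin{lemma}\label{L:AS}
For every rational $\theta\in(0,1)$ there is $c_1=c_1(n,\theta)$ with the following property. If $c\geq c_1$ and $F$ is the general fibre of $\pi_c$, then $K_X+\Delta+(t(F)-\theta)H$ is not pseudo-effective.
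\end{lemma}
\begin{proof}
Suppose that it is. Put $N=K_X+\Delta+nH$, $j=\max\{m-1,0\}$ and $a=n-t(F)-j$. Thus $a=1/2$ if $F$ is not linear and $a=1$ otherwise, and our assumption is that $N-(j+a+\theta)H$ is pseudo-effective. With $\epsilon=\theta/(4n+8)$, set
\[
R=N-(j+a+\theta/2)H-\epsilon M .
\]
Then
\[
R=(1-\epsilon)\bigl(N-(j+a+\theta)H\bigr)+\epsilon(N+H-M)+\bigl(\theta/2-\epsilon(j+a+\theta+1)\bigr)H .
\]
The second term is effective by Proposition~\ref{P:residue}, and the last coefficient is positive. So $R$ is big, and we can write $R\sim_\Q2A+B$ with $A$ ample and $B$ effective.

Let $X=X_0\supset X_1\supset\dots\supset X_j=Y$ be cut out by general members of $|H|$, and let $y\in Y$ be a general point. Then $y\in U_0$ and $y\notin B$. Consider the ample divisor
\[
A'=\bigl((a+\theta/2)H+\epsilon M+A\bigr)|_Y
\]
and a subvariety $Z\subset Y$ through $y$, of dimension $i>0$. If $\delta(Z)>c$, then $A'^i\cdot Z>\epsilon^ic$. If $\delta(Z)\leq c$, then $Z$ lies in the fibre $F$ through $y$. In that case $m>0$ and $Z$ is a general curve section of $F$, so that
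\[
A'\cdot Z>(a+\theta/2)\deg F\geq1+\theta/2 .
\]
If $c$ is large in terms of $n$ and $\theta$, the theorem of Angehrn and Siu therefore applies with $\gamma_1=1+\theta/2$ and $\gamma_i=\epsilon c^{1/n}$ for $i\geq2$. Let $\Theta\equiv A'$ be the resulting divisor.

We have $(N-jH)|_Y\equiv\Theta+B|_Y+A|_Y$, and $y$ is an isolated zero of $\Jcal(\Theta+B|_Y)$. By Nadel vanishing \cite[Thm.~9.4.8]{La}, the sheaf $\Ocal_Y(K_Y+N-jH)\otimes\Jcal(B|_Y)$ has a section that is nonzero at $y$. Multiplier ideals commute with restriction to general members of $|H|$ \cite[Ex.~9.5.9]{La}, and for $i<j$ Nadel vanishing gives
\[
\mathrm H^1\bigl(X_i,\Ocal(K_{X_i}+N-(i+1)H)\otimes\Jcal(B|_{X_i})\bigr)=0 .
\]
Hence our section lifts, step by step, to a nonzero section of $K_X+N$. This contradicts Proposition~\ref{P:residue}.
\end{proof}

On the other hand, an adjoint divisor that is not pseudo-effective produces curves with small $\delta$.

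\begin{lemma}\label{L:Mori}
For every rational $\lambda\in(0,1)$ there is $c_2=c_2(n,\lambda)$ with the following property. Suppose that $K_X+\lambda\Delta+\lambda tH$ is not pseudo-effective for some rational $t\geq1$, and let $\Sigma\subset X$ be closed of codimension at least two. Then through a general point of $X$ there is an irreducible curve $C$, disjoint from $\Sigma$, with
\[
(K_X+\lambda\Delta+\lambda tH)\cdot C<0\qquad\text{and}\qquad\delta(C)\leq c_2 .
\]
\end{lemma}
\begin{proof}
Choose a general $\Theta\sim_\Q\lambda tH$ with coefficients at most $\lambda$. The pair $(X,\lambda\Delta+\Theta)$ has all its log discrepancies at least $1-\lambda$. By \cite[Cor.~1.3.3]{BCHM}, a minimal model program for this pair ends with a Mori fibre space $X'\to T$. The general fibre $G$ is a Fano variety with log discrepancies at least $1-\lambda$, and such varieties form a bounded family \cite[Thm.~1.1]{Bi}. So $G$ has a very ample divisor whose general curve sections $C$ have $-K_G\cdot C$ bounded in terms of $n$ and $\lambda$.

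The map $X'\dashrightarrow X$ is an open immersion away from a subset of codimension at least two. A general $C$ avoids this subset and the preimage of $\Sigma$, so we may regard it as a curve in $X\setminus\Sigma$. It satisfies
\[
\lambda\Delta\cdot C+\lambda tH\cdot C<-K_X\cdot C=-K_G\cdot C .
\]
This bounds $\Delta\cdot C$ and $H\cdot C$. Finally, $\delta(C)\leq(K_X+\Delta+(n+1)H)\cdot C$ by Proposition~\ref{P:residue}.
\end{proof}

We can now prove the structure theorem.

\begin{theorem}\label{T:fibration}
There is a constant $c(n)$ such that, for every reduced homaloidal hypersurface $D\subset\P^n$, there is a fibration of $\P^n$ whose general fibre $F$ satisfies
\[
\delta(F)\leq c(n)\qquad\text{and}\qquad m:=\dim F\geq n/2 .
\]
If $k>c(n)$, then moreover:
\begin{enumerate}[{\rm1.}]
\item $m<n$ and $\dim(F\cap\sing(D))=m-1$;
\item $K_{\wt F}+\Delta_F+t(F)H$ is not big, for some resolution $\wt F$ as in Lemma~\ref{L:lift}.
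\end{enumerate}
\end{theorem}
\begin{proof}
By a theorem of Birkar and Zhang \cite[Thm.~8.1]{BZ}, there is a rational $\lambda\in(0,1)$, depending only on $n$, with the following property. Let $Y$ be smooth and projective of dimension at most $n$, let $\Gamma$ be a reduced divisor with simple normal crossings, let $A$ be a nef Cartier divisor and let $2t$ be a positive integer. If $K_Y+\Gamma+tA$ is big, then so is $K_Y+\lambda\Gamma+\lambda tA$.

Take $\theta=1-\lambda$ and $c=\max\{1,c_1,c_2\}$. We use the fibration $\pi=\pi_c$ and the constant $c(n)=(nc)^n$. If $m=n$, then $k\leq\delta(\P^n)\leq c(n)$ and there is nothing more to prove. Assume $m<n$, so that $t=t(F)\geq1$ and $\lambda t\leq t-\theta$.

By Lemma~\ref{L:AS}, $K_X+\lambda\Delta+\lambda tH$ is not pseudo-effective. Take a projective model for the base of $\pi$, and apply Lemma~\ref{L:Mori} with $\Sigma$ the indeterminacy locus of $\pi$ on $X$. The resulting curves $C$ lie in fibres of $\pi$, so $m>0$. Resolve $\pi$ by blowing up over $\Sigma$, keeping simple normal crossings for the preimage of $\Delta$, and let $\wt F$ be the general fibre of the resulting morphism. The curves $C$ cover $\wt F$. As they avoid $\Sigma$, we have
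\[
(K_{\wt F}+\lambda\Delta_F+\lambda tH)\cdot C=(K_X+\lambda\Delta+\lambda tH)\cdot C<0 .
\]
By the choice of $\lambda$, the divisor $K_{\wt F}+\Delta_F+tH$ is not big. Lemma~\ref{L:lift} then gives $n-m\leq t\leq m$.

Finally, a general curve section of $F$ has $\delta\leq c(n)$. If $k>c(n)$, it must meet $\sing(D)$.
\end{proof}

When the fibres are as small as the theorem allows, they can be described.

\begin{cor}\label{C:fibres}
In Theorem~\ref{T:fibration}, suppose $k>c(n)$.
\begin{enumerate}[{\rm1.}]
\item If $n=2m$, then $F$ is linear and $F\cap D$ is a hyperplane of $F$.
\item If $n=2m-1$ and $F$ is linear, then $F\cap D$ is a quadric or a union of hyperplanes of a pencil.
\item If $n=2m-1$ and $F$ is not linear, then $F\cap D$ is a linear space of dimension $m-1$, and $F$ is fibred by linear spaces of dimension $m-1$, each meeting $D$ in a linear space of dimension $m-2$.
\end{enumerate}
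Here all intersections are set-theoretic.
\end{cor}
\begin{proof}
In the first case $t(F)\leq m$ forces $F$ to be linear and $t(F)=m$. Then $K_{\wt F}+\Delta_F+(m-1)H$ is not effective, and Lemma~\ref{L:lift} shows that a general line of $F$ meets $D$ in a single point.

In the second case $t(F)=m-1$. Let $k'$ be the degree of the reduced hypersurface $F\cap D$ of $F$, and let $\gamma$ be its log canonical threshold. We may assume $k'\geq3$. The class $K_{\wt F}+\Delta_F-(\gamma k'-m-1)H$ is effective, so $\gamma\leq2/k'$. The threshold of the affine cone is at most $\gamma<1$, so its non-klt locus has codimension $e\geq2$. By \cite[Thm.~0.2]{dFEM}, that threshold is at least $e/k'$, and equality holds only for a form in $e$ variables. Hence $F\cap D$ is defined by a binary form.

In the third case $t(F)=m-1/2$. By Lemma~\ref{L:lift}, the general curve section of $\wt F$ is rational and meets $\Delta_F$ once. The general linear sections of $\wt F$ then have irregularity zero, so $h^0(\wt F,H)=\deg F+m$. Thus $F$ is a finite birational projection of a variety $F'$ of minimal degree. The preimage of $D$ in $F'$ is an ample Cartier divisor supported on a linear space $Y'$.

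Now $F'$ is a cone, possibly with empty vertex, over a smooth variety $F_0$ of degree at least two \cite{EH}. The space $Y'$ contains the vertex, since $F'$ is not linear. So $F_0$ carries an ample divisor of degree one, and the Hodge index theorem forces $\dim F_0=1$. Then $Y'$ is a ruling of $F'$, and the images of the other rulings are the required linear spaces.
\end{proof}

\section{The singular locus and Cremona transformations}

Corollary~\ref{C:fibres} leads us to study fibrations by linear spaces on which $f$ is a power of a linear form.

\begin{lemma}\label{L:linear}
Let $k\geq n+2$. Suppose that $\P^n$ has a fibration whose general fibre is a linear space $\Pi$ of dimension $r\geq1$, and that $\Lambda=\Pi\cap D$ is a hyperplane of $\Pi$.
\begin{enumerate}[{\rm1.}]
\item The spaces $\Lambda$ lie in $\sing(D)$ and form a family of dimension at least $r$.
\item If $r\geq2$ and $\dim\sing(D)\leq r$, they all lie in one linear space of dimension $r$.
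\item If they all lie in one linear space of dimension $r$, then $n\geq2r+1$. If moreover $n=2r+1$, then $f$ has the form \eqref{eq:cremona} with $G$ birational.
\end{enumerate}
\end{lemma}
\begin{proof}
The restriction of $f$ to $\Pi$ is the $k$-th power of an equation of $\Lambda$. So $\Lambda\subset\sing(D)$ by Lemma~\ref{L:lines}, and the hyperplane $\nabla f(x)$ contains $\Lambda$ for $x\in\Pi\setminus\Lambda$. Since the polar map is dominant, a general hyperplane contains some $\Lambda$. Containing a given $\Lambda$ imposes $r$ conditions, and the first assertion follows.

In the second case the spaces $\Lambda$ sweep out a variety of dimension $r$, on which they form a family of divisors of dimension at least two. Two general points of this variety lie on a common $\Lambda$, so it is linear.

For the third assertion, let $Y=\{x=0\}$ be the linear space in question, in coordinates $x\in\C^{n-r}$ and $y\in\C^{r+1}$. It is swept out by the $\Lambda$, so $Y\subset\sing(D)$. A general $\Pi$ spans with $Y$ a space $Y_x\cong\P^{r+1}$, and the fibres contained in $Y_x$ form a pencil of hyperplanes. A general member of the pencil meets $D$ only inside $Y$. Hence every component of $D\cap Y_x$ other than $Y$ belongs to the pencil. There is such a component, because $f$ depends on $y$. So the axis of the pencil lies in $D$, and is equal to $\Lambda$.

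Thus $\Lambda$ depends only on $[x]$. Write its equation in $Y$ as $\sum G_i(x)y_i=0$. The map $G\colon\P^{n-r-1}\dashrightarrow\P^r$ is dominant by the first assertion, whence $n\geq2r+1$. Moreover $f(x,y)=\varphi(x,w)$, where
\[
w=y_0+u_1y_1+\dots+u_ry_r,\qquad u_i=G_i/G_0,\qquad \varphi(x,w)=f(x,w,0,\dots,0).
\]

Let $n=2r+1$. The polar degree is the number of solutions in $V$ of $\nabla f/f=(\xi,\eta)$ for general $(\xi,\eta)$. These equations read
\[
u_i(x)=\frac{\eta_i}{\eta_0},\qquad \frac{\varphi_w}{\varphi}=\eta_0,\qquad \frac{\nabla_x\varphi}{\varphi}+\eta_0\sum_{i=1}^r y_i\nabla u_i=\xi .
\]
The first group confines $x$ to $d_t(G)$ lines through the origin, where $d_t(G)$ is the topological degree of $G$. Along such a line the $\nabla u_i$ form a basis of its annihilator. So the other equations prescribe $d\log\varphi$ on the plane formed by the line and the $w$-axis, and then determine $y$ uniquely.

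On that plane $\varphi$ is a binary form with $\deg_yf+1$ distinct roots: one at $x=0$, because $Y\subset D$, and $\deg_yf$ simple ones, because $f$ is reduced. Its polar degree is one less than this number. We conclude that
\begin{equation}\label{eq:product}
d_t(D)=d_t(G)\cdot\deg_yf .
\end{equation}
Hence $G$ is birational and $f$ has degree one in $y$. Multiplying the $G_i$ by a common factor, we get \eqref{eq:cremona}.
\end{proof}

\begin{theorem}\label{T:extremal}
Let $D\subset\P^n$ be a reduced homaloidal hypersurface of degree $k>\max\{c(n),n+1\}$. Then
\[
\dim\sing(D)\geq(n-1)/2 .
\]
If equality holds, then $n=2r+1$ and, in suitable coordinates,
\[
f=G_0(x)\,y_0+\dots+G_r(x)\,y_r+g(x),
\]
where the $G_i$ are forms of degree $k-1$, possibly with a common factor, that define a Cremona transformation of $\P^r$.

Conversely, for $k\geq3$ every reduced form of this kind is homaloidal, and its singular locus has dimension $r$ when $g$ is general.
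\end{theorem}
\begin{proof}
Suppose $\dim\sing(D)\leq(n-1)/2$, and take the fibration of Theorem~\ref{T:fibration}. We have $n/2\leq m\leq\dim\sing(D)+1$, so $n=2m$ or $n=2m-1$. If $n=2m$, then Corollary~\ref{C:fibres} and Lemma~\ref{L:linear} give infinitely many linear spaces of dimension $m-1$ in $\sing(D)$, which is impossible.

So $n=2r+1$ with $r=m-1$, and $\dim\sing(D)=r$. The general fibre $F$ contains an $r$-dimensional component $Y$ of $\sing(D)$, which we may take to be independent of $F$. By Lemma~\ref{L:linear}, it suffices to show that $Y$ is linear and that $F$ is fibred by linear spaces of dimension $r$, each meeting $D$ in a hyperplane of $Y$.

If $F$ is not linear, this is the third case of Corollary~\ref{C:fibres}. If $F$ is linear, then $Y$ is the intersection of two fibres, hence a hyperplane of $F$. By the second case of the corollary, $F\cap D$ is a union of hyperplanes of a pencil, one of which is $Y$. It is not equal to $Y$, by the first assertion of Lemma~\ref{L:linear} with $\Pi=F$. So the pencil is uniquely determined, and its members are the required spaces.

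For the converse, the computation of \eqref{eq:product} gives $d_t(D)=1$. The linear system spanned by $\sum G_iy_i$ and all forms $g(x)$ has base locus $\{x=0\}$. By Bertini's theorem its general member is singular exactly there.
\end{proof}

\section{Homaloidal threefolds of large degree}

In this section $n=4$. Put $q=x_0x_3+x_1x_4$, and consider the forms
\begin{equation}\label{eq:conic}
f=a_{11}q^2+2a_{12}qx_2+a_{22}x_2^2+2a_{13}q+2a_{23}x_2+a_{33},
\end{equation}
where $(a_{ij})$ is a symmetric matrix of binary forms in $x_0,x_1$ of the appropriate degrees.

\begin{theorem}\label{T:main}
There is a constant $k_0$ such that every reduced homaloidal hypersurface in $\P^4$ of degree $k>k_0$ is given, in suitable coordinates, by one of the following:
\begin{enumerate}[{\rm1.}]
\item A form \eqref{eq:conic} with $\det(a_{ij})=0$ and $a_{11}a_{22}\neq a_{12}^2$.
\item A form \eqref{eq:conic} with $\det(a_{ij})\neq0$ and $a_{11}a_{22}=a_{12}^2$.
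\item A form $f$ with
\[
f(1,x_1,x_2,x_3,x_4)=a(u)\,(x_3+ux_4)+b_0(u)+b_1(u)\,x_1+b_2(u)\,x_1^2,
\]
where $u=x_2+x_1^2$ and $a\neq0$, $b_0,b_1,b_2$ are polynomials in one variable.
\end{enumerate}
Conversely, every reduced form of degree $k\geq3$ of one of these types is homaloidal.
\end{theorem}

Let $D\subset\P^4$ be homaloidal of large degree, and take the fibration of Theorem~\ref{T:fibration}. Its fibres have dimension two or three. Dimension two is excluded by Corollary~\ref{C:fibres} and Lemma~\ref{L:linear}, since $\dim\sing(D)\leq2$ and $n<5$. So the fibration is a pencil
\[
u=P/Q,
\]
where $P,Q$ are coprime forms of some degree $h$. The general member $F=F_u=Z(P-uQ)$ is reduced and irreducible, and $h\leq\delta(F)\leq c(4)$.

Let $F^\circ\subset V\setminus\{0\}$ be the cone over $F\setminus(D\cup Z(P,Q))$. It is smooth of dimension four. We shall work with the smooth five-dimensional variety
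\[
\Lcal=\bigl\{(x,\xi)\in F^\circ\times V^*\ \big|\ \xi-\nabla f(x)/f(x)\ \text{vanishes on } T_xF^\circ\bigr\},
\]
which is a bundle of affine lines over $F^\circ$.

\begin{proposition}\label{P:pencil}
If $k$ is large enough, then $Z(P,Q)\subset D$, and the projection $\Lcal\to V^*$ is not dominant.
\end{proposition}
\begin{proof}
We show that $M^4$ is bounded if either assertion fails. This is enough, since $k\leq M^4$.

If $Z(P,Q)$ meets $U$, then $F^2\cdot M^2\geq1$ on $X$, and the Hodge index theorem gives $M^4\leq(F\cdot M^3)^2=\delta(F)^2$. So we may assume $Z(P,Q)\subset D$. After further blow-ups over $D$, the pencil is a morphism $u\colon X\to\P^1$.

Suppose that $\Lcal\to V^*$ is dominant for general $F$. Its fibre over a general $\ell$ is then finite and nonempty. This fibre is the set of points of $(F\cap U)\setminus H_\ell$ at which $s_\ell$ is a multiple of $du$. It is cut out by the maximal minors of the matrix with rows $\ell$, $\nabla f$ and $Q\nabla P-P\nabla Q$, which are sections of $(2h-1)H+L$. By B\'ezout's theorem it has at most
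\[
\kappa=(2h)^3\delta(F)
\]
points. As $F$ varies, these points trace a curve.

The pairs $(x,\ell)$ with $x\in U$ and $\ell\in\langle\nabla f(x),\nabla u(x)\rangle$ form an irreducible variety that dominates $X$. For a general such pair, let $S\subset X$ be the component through $x$ of the curve just described. It passes through a general point of $X$, and $1\leq F\cdot S\leq\kappa$.

On the normalization of $S$ write $s_\ell=\beta\,du$, where $\beta$ is a rational section of $H$ and $du$ is regarded as a rational section of the pull-back of $\Omega^1_X(\log\Delta)$. The poles of $du$ have total order at most $2F\cdot S\leq2\kappa$. By Proposition~\ref{P:residue}, the zeros of $s_\ell$ have total order equal to the multiplicity of $S$ at one point of $X$, which is at most $F\cdot S\leq\kappa$. So $\beta$ has at most $3\kappa$ zeros. If $\Gamma$ is its divisor of poles, this means that
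\[
H\cdot S+\deg\Gamma\leq3\kappa .
\]
The relation $s_\ell=\beta\,du$ shows that on $S$ the polar map is given by the vector
\[
kQ^2\,\nabla\ell+\beta\,(Q\nabla P-P\nabla Q),
\]
whose entries are sections of $2hH+\Gamma$. Hence $L\cdot S\leq6h\kappa$ and $M\cdot S\leq9h\kappa$.

It follows that $M-(9h\kappa+1)F$ is negative on curves through general points, and so is not big. As $M$ and $F$ are nef, Siu's criterion \cite[Thm.~2.2.15]{La} gives $M^4\leq4(9h\kappa+1)\,\delta(F)$.
\end{proof}

From now on $k\geq6$ is large enough for Proposition~\ref{P:pencil} to hold.

\begin{proposition}\label{P:cones}
In suitable coordinates, $P,Q\in\C[x_0,x_1,x_2]$ and
\begin{equation}\label{eq:derivation}
Q\,\frac{\partial f}{\partial x_4}=P\,\frac{\partial f}{\partial x_3}.
\end{equation}
\end{proposition}
\begin{proof}
The polar map is birational, so it sends a general $F$ to a hypersurface $F^*\subset\check\P^4$ that moves with $u$. The closure of the image of $\Lcal\to V^*$ is irreducible, is not all of $V^*$, and contains the cone over $F^*$. Hence it is equal to this cone.

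On $\Lcal$ we have $\xi\cdot dx=d\log f$ and $\xi\cdot x=k$. So $\Lcal$ is Lagrangian in $V\times V^*$, and $x\cdot d\xi=-d\log f$ on it. Let $(x,\xi)\in\Lcal$ be general, and let $v=v(\xi)\in V$ be a vector defining the tangent hyperplane of $F^*$ at $\xi$. The Lagrangian condition says that the fibre of $\Lcal$ over $\xi$ is tangent to $v$ near $x$. It therefore contains an open piece of the line $x+\C v$, along which $d\log f=0$. We conclude that
\begin{equation}\label{eq:line}
f(x+tv)=f(x)\quad\text{and}\quad(x+tv,\xi)\in\Lcal\qquad\text{for all }t\in\C .
\end{equation}

The points $[v]$ trace out the dual variety $\Sigma$ of $F^*$. Letting $u$ vary and applying Lemma~\ref{L:lines}, we get $\Sigma\subset\sing(D)$. If $\Sigma$ were a surface, it would be a component of $\sing(D)$, and its dual $F^*$ would not move. So $\dim\Sigma\leq1$.

Suppose that $\Sigma$ is a curve. Choose a local parametrization $v(s)$, where $s=s(\xi)$. By biduality,
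\[
\xi\cdot v(s)=\xi\cdot v'(s)=0 .
\]
Assume first that $s$ is not constant on the fibres of $\Lcal\to F^\circ$. Then \eqref{eq:line} shows that, for general $x\in F^\circ$, all the vectors $v(s)$ are tangent to $F^\circ$ at $x$ and are killed by $df$. Every $\xi$ then vanishes on the span of $\Sigma$, which is absurd since $F^*$ is a hypersurface.

So $s$ is locally a function on $F^\circ$. It is invariant under scaling, and $ds(v)=0$ by \eqref{eq:line}. All the covectors $\xi$ over $x$ kill $v'$, so $v'\in T_xF^\circ$ and $df(v')=0$. For each $t\in\C$, the map $(x,\xi)\mapsto(x+tv(s(\xi)),\xi)$ is a local isomorphism of $\Lcal$. Since $\Lcal\to F^\circ$ is a submersion at every point, the induced map $x\mapsto x+tv(s(x))$ is a local isomorphism of $F^\circ$. Its differential sends $v'$ to $(1+t\,ds(v'))\,v'$. This is nonzero for all $t$, so $ds(v')=0$.

Thus a general level set of $s$, which has dimension three, is everywhere tangent to $x$ and to the constant vectors $v,v'$. These three vectors are independent, as the tangent lines of $\Sigma$ do not fill $F$. So the level set is an open piece of the linear space $\langle x,v,v'\rangle$, and on it $f$ is constant in the directions $v,v'$. In other words, the components of the general fibres of the rational map $x\mapsto(u,[v])$ are planes, each meeting $D$ in a line. This contradicts Lemma~\ref{L:linear}.

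Hence $\Sigma$ is a point $v(u)$, and $F^*$ is the hyperplane $v(u)^\perp$. A general point of $\check\P^4$ lies on $F_u^*$ for exactly one $u$, so $u\mapsto v(u)$ is an isomorphism onto a line. Choose a basis $e_0,\dots,e_4$ of $V$ with $v(u)=e_4-ue_3$. Then \eqref{eq:line} gives \eqref{eq:derivation}.

Finally, the lines $x+\C v(u)$ lie in $F^\circ$, where $Q$ does not vanish. So $Q$ is constant on them, and so is $P=uQ$. The derivatives of $P$ and $Q$ in the direction $v(u)$ thus vanish on $F_u$. They have degree less than $h$, so they are zero. This holds for general $u$, hence $P$ and $Q$ do not involve $x_3,x_4$.
\end{proof}

Equation \eqref{eq:derivation} reduces the computation of the polar degree to a surface. We write $e(\cdot)$ for the topological Euler characteristic.

\begin{lemma}\label{L:euler}
Let $P,Q\in\C[x_0,x_1,x_2]$ be coprime forms of degree $h\geq1$. Let $D=Z(f)\subset\P^4$ be any hypersurface that contains $Z(P,Q)$ and satisfies \eqref{eq:derivation}. For general $u$, let $K=Z(P-uQ,\,x_4)$. Then, for a general hyperplane $H$,
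\[
d_t(D)=e\bigl(K\setminus(D\cup H)\bigr).
\]
\end{lemma}
\begin{proof}
The formula of Dimca and Papadima (\cite[Thm.~1]{DP}, see also \cite[\S4]{FM}) says that $d_t(D)=(-1)^ne(U\setminus H)$ for any hypersurface in $\P^n$. We compute this number along the fibres $U_u$ of the morphism $P/Q\colon U\to\P^1$.

By \eqref{eq:derivation}, each $U_u$ is a union of lines through the point $v(u)=[e_4-ue_3]$, with that point removed. If $v(u)\notin H$, then $U_u\setminus H$ is a $\C^*$-bundle and contributes zero. There is exactly one $u$ with $v(u)\in H$, and it is general. For this value, $U_u\setminus H$ is a $\C$-bundle over $K\setminus(D\cup H)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
By Propositions~\ref{P:pencil} and \ref{P:cones}, we may apply Lemma~\ref{L:euler}. The surface $K$ is the cone over the irreducible plane curve $C=Z(P-uQ)$. By Bertini's theorem and \eqref{eq:derivation}, the divisor of $f$ on $K$ is reduced away from $Z(P,Q)$.

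Suppose $h=1$, say $P=x_1$ and $Q=x_0$. Then \eqref{eq:derivation} and Gauss's lemma give $f\in\C[x_0,x_1,x_2,q]$. Here $K$ is a plane, and Lemma~\ref{L:euler} says that $d_t(D)$ is the polar degree of the curve $D\cap K$. This curve contains the line $x_0=0$. By Dolgachev's theorem, it is homaloidal if and only if its affine part is a pair of crossing lines or a parabola. This means that $f$ is of the first or of the second type.

Suppose $h\geq2$. The surface $K^\circ=K\setminus Z(P,Q)$ is a line bundle over the complement in $C$ of the base points of the pencil, and $H$ cuts out a section of it. So $e(K^\circ\setminus H)=0$, and
\begin{equation}\label{eq:curve}
d_t(D)=-e(Z\setminus H),\qquad Z=D\cap K^\circ .
\end{equation}
Let $Z_i$ be the components of the curve $Z$, and suppose that the normalization of $Z_i$ has genus $g_i$ and $p_i\geq1$ punctures. Then
\[
1=d_t(D)\geq\sum_i\,(2g_i-2+p_i+\deg Z_i),
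\]
and the inequality is strict if two components meet.

A ruling of the cone contributes zero to this sum. Any other component has degree at least $h$ and contributes at least $\deg Z_i-1\geq1$. If $Z$ consisted of rulings, \eqref{eq:curve} would give $d_t(D)=0$. So exactly one component $Z_1$ is not a ruling. It has degree two and one puncture, and it meets no other component. It follows that $h=2$ and that the closure of $Z_1$ is a plane section of $K$ missing the vertex. Such a section meets every ruling, so $Z=Z_1$. Its punctures correspond to the base points of the pencil, so there is only one base point.

A pencil of conics with smooth general member and a single base point is spanned by a smooth conic and the square of a tangent line. A change of basis of the pencil is compensated by a change of $e_3,e_4$, so we may take $P=x_0x_2+x_1^2$ and $Q=x_0^2$.

In the chart $x_0=1$ use the coordinates $u=x_2+x_1^2$, $x_1$, $w=x_3+ux_4$ and $x_4$. By \eqref{eq:derivation}, $f$ is a polynomial in $u,x_1,w$. For general $u$ it is a reduced equation of $Z_1$, which is the graph of a polynomial $w=w(x_1)$ of degree at most two. Hence $f$ is of the third type.

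Conversely, a form of degree $k\geq3$ of any of the three types satisfies \eqref{eq:derivation} for the corresponding $P,Q$. It also vanishes on the plane $Z(P,Q)=Z(x_0,x_1)$. This is clear for \eqref{eq:conic}, and for the third type it holds because $f|_{F_u}$ is $x_0^{k-1}$ times a linear form. So Lemma~\ref{L:euler} applies. It gives $d_t(D)=1$, by Dolgachev's theorem for the first two types and by \eqref{eq:curve} for the third.
\end{proof}

\section{Applications}

\begin{example}
Each family of Theorem~\ref{T:main} contains irreducible hypersurfaces of arbitrarily large degree. For general binary forms $\alpha,\beta$ in $x_0,x_1$ of suitable degrees, and $P=x_0x_2+x_1^2$, we may take
\[
\alpha q^2-\beta x_2^2,\qquad \alpha q+\beta x_2^2,\qquad x_0^{2j-1}x_3+x_0^{2j-3}Px_4+P^j\quad(j\geq3).
\]
The last one is singular only along the plane $Z(x_0,x_1)$, where its multiplicity is $j=k/2$. The members of the first two families have a plane of multiplicity $k-2$, so the third family cannot be omitted.

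The theorem also determines the birational type of an irreducible homaloidal threefold of large degree. Those of the second and third types are rational. One of the first type is birational to $\P^2\times\Gamma$, where $\Gamma$ is the double cover of $\P^1$ that separates the two lines. In the first example above $\Gamma$ has genus $k-4$.
\end{example}

\begin{example}
A normal hypersurface in $\P^n$ has a singular locus of dimension at most $n-3$. By Theorem~\ref{T:extremal}, normal homaloidal hypersurfaces have bounded degree for $n\leq4$. In $\P^5$ they exist in every degree $k\geq3$, and those of large degree all have the form
\[
G_0(x)\,y_0+G_1(x)\,y_1+G_2(x)\,y_2+g(x)
\]
for a plane Cremona transformation $G$.

For the extremal hypersurfaces of large degree in $\P^{2r+1}$, the fibres in Theorem~\ref{T:fibration} have dimension exactly $r+1$. So the bound $m\geq n/2$ is optimal for odd $n$.
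\end{example}

\begin{example}
Some hypothesis on the degree is needed in Theorem~\ref{T:main}. Consider the form of degree nine
\[
f=x_0\Bigl(x_0^7x_4+\bigl(x_0^3x_3+(x_0x_2+x_1^2)^2\bigr)^2\Bigr).
\]
In the chart $x_0=1$ put $g_1=x_2+x_1^2$ and $g_2=x_3+g_1^2$. Then
\[
(f_{x_1}:f_{x_2}:f_{x_3}:f_{x_4})=(8x_1g_1g_2:4g_1g_2:2g_2:1).
\]
These ratios determine $x_1,x_2,x_3$, and then $f_{x_0}$ determines $x_4$. So $f$ is homaloidal.

A form of one of our three types has multiplicity at least $k-2$ along the line $\langle e_3,e_4\rangle$, and the ratio $f_{x_3}/f_{x_4}$ is constant in the directions of that line. For the present form the points of multiplicity at least seven lie on $Z(x_0,x_1,x_2)$, and $f_{x_3}/f_{x_4}=2g_2$ depends on $x_3$. So it is not of these types in any system of coordinates, and $k_0\geq9$.
\end{example}

\begin{thebibliography}{BDELU}

\bibitem[AS]{AS} U. Angehrn and Y.-T. Siu, \emph{Effective freeness and point separation for adjoint bundles}, Invent. Math. \textbf{122} (1995), 291--308.

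\bibitem[BDELU]{BDELU} F. Bastianelli, P. De Poi, L. Ein, R. Lazarsfeld and B. Ullery, \emph{Measures of irrationality for hypersurfaces of large degree}, Compos. Math. \textbf{153} (2017), 2368--2393.

\bibitem[Bi]{Bi} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. \textbf{193} (2021), 347--405.

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem[BZ]{BZ} C. Birkar and D.-Q. Zhang, \emph{Effectivity of Iitaka fibrations and pluricanonical systems of polarized pairs}, Publ. Math. IH\'ES \textbf{123} (2016), 283--331.

\bibitem[CRS]{CRS} C. Ciliberto, F. Russo and A. Simis, \emph{Homaloidal hypersurfaces and hypersurfaces with vanishing Hessian}, Adv. Math. \textbf{218} (2008), 1759--1805.

\bibitem[dFEM]{dFEM} T. de Fernex, L. Ein and M. Musta\c{t}\u{a}, \emph{Bounds for log canonical thresholds with applications to birational rigidity}, Math. Res. Lett. \textbf{10} (2003), 219--236.

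\bibitem[DP]{DP} A. Dimca and S. Papadima, \emph{Hypersurface complements, Milnor fibers and higher homotopy groups of arrangements}, Ann. of Math. \textbf{158} (2003), 473--507.

\bibitem[DS]{DS} A. Dimca and G. Sticlaru, \emph{Mixed multiplicities, Hilbert polynomials and homaloidal surfaces}, arXiv:1507.08543.

\bibitem[Do]{Do} I. Dolgachev, \emph{Polar Cremona transformations}, Michigan Math. J. \textbf{48} (2000), 191--202.

\bibitem[EKL]{EKL} L. Ein, O. K\"uchle and R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. \textbf{42} (1995), 193--219.

\bibitem[EH]{EH} D. Eisenbud and J. Harris, \emph{On varieties of minimal degree (a centennial account)}, Proc. Sympos. Pure Math. \textbf{46}, Part 1 (1987), 3--13.

\bibitem[FM]{FM} T. Fassarella and N. Medeiros, \emph{On the polar degree of projective hypersurfaces}, J. London Math. Soc. \textbf{86} (2012), 259--271.

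\bibitem[FP]{FP} T. Fassarella and J. V. Pereira, \emph{On the degree of polar transformations. An approach through logarithmic foliations}, Selecta Math. \textbf{13} (2007), 239--252.

\bibitem[GN]{GN} P. Gordan and M. Noether, \emph{Ueber die algebraischen Formen, deren Hesse'sche Determinante identisch verschwindet}, Math. Ann. \textbf{10} (1876), 547--568.

\bibitem[GH]{GH} P. Griffiths and J. Harris, \emph{Residues and zero-cycles on algebraic varieties}, Ann. of Math. \textbf{108} (1978), 461--505.

\bibitem[Hu1]{Hu1} J. Huh, \emph{The maximum likelihood degree of a very affine variety}, Compos. Math. \textbf{149} (2013), 1245--1266.

\bibitem[Hu2]{Hu2} J. Huh, \emph{Milnor numbers of projective hypersurfaces with isolated singularities}, Duke Math. J. \textbf{163} (2014), 1525--1548.

\bibitem[HK]{HK} J.-M. Hwang and J. Keum, \emph{Seshadri-exceptional foliations}, Math. Ann. \textbf{325} (2003), 287--297.

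\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Singularities of pairs}, Proc. Sympos. Pure Math. \textbf{62}, Part 1 (1997), 221--287.

\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem[Na]{Na} A. Nadel, \emph{The boundedness of degree of Fano varieties with Picard number one}, J. Amer. Math. Soc. \textbf{4} (1991), 681--692.

\bibitem[SST]{SST} D. Siersma, J. Steenbrink and M. Tib\u{a}r, \emph{On Huh's conjectures for the polar degree}, J. Algebraic Geom. \textbf{30} (2021), 189--203.

\bibitem[ST]{ST} D. Siersma and M. Tib\u{a}r, \emph{Polar degree of hypersurfaces with 1-dimensional singularities}, arXiv:2105.05743.

\end{thebibliography}

\end{document}
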